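\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\let\defn\textbf
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The optimal degree growth for Borel structurability\\ by contractible simplicial complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the least $\Delta_n$ such that every countable Borel equivalence relation structurable by $n$-dimensional contractible simplicial complexes embeds into one structurable by such complexes with at most $\Delta_n$ edges at each vertex is $2^{n/2+o(n)}$. The previous bounds, from a paper of Chen, were $n+1 \le \Delta_n = O(n^2 2^n)$. The upper bound uses a random covering of Euclidean space. The lower bound uses a discrete analogue of the Schoen--Yau descent, and also shows that every triangulation of the $n$-torus has at least $2^{n/2}$ vertices.
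\end{abstract}

\section{Introduction}
\label{sec:intro}

A countable Borel equivalence relation is \defn{structurable} by a class of simplicial complexes if its equivalence classes can be equipped, in a Borel way, with complexes from that class (see Section~\ref{sec:prelims}). For contractible complexes of dimension $1$ this is treeability; the higher-dimensional notion goes back to Gaboriau \cite{Ga}. Say that a complex has \defn{degree at most $d$} if no vertex lies in more than $d$ edges.

Let $\Delta_n$ be the least $d$ with the following property: every countable Borel equivalence relation structurable by $n$-dimensional contractible complexes Borel embeds into one structurable by $n$-dimensional contractible complexes of degree at most $d$. Jackson--Kechris--Louveau \cite[3.10]{JKL} proved that $\Delta_1 = 3$. Chen \cite{Ch} proved that $\Delta_n$ is always finite, with
\[
\Delta_n \le M_n := 2^{n-1}(n^2+3n+2)-2.
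\]
The same paper observes that Gaboriau's work gives $\Delta_n \ge n+1$, and leaves the optimal value open. We know of no later improvement to either bound. Here we determine the exponential growth rate of $\Delta_n$.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that for all $n \ge 1$,
\[
2^{n/2} - 1 \;\le\; \Delta_n \;\le\; B_n := C\, n^6\, e^{\sqrt{2n \ln n}}\; 2^{n/2}.
\]
In particular, $\lim_{n \to \infty} \Delta_n^{1/n} = \sqrt2$.
\end{theorem}

We do not find the exact value of $\Delta_n$: the two bounds differ by a factor $2^{O(\sqrt{n \log n})}$, and they improve on those of \cite{Ch} only when $n$ is large.

For \defn{compressible} relations, i.e., those without an invariant Borel probability measure, no embedding is needed.

\begin{corollary}
\label{cor:compr}
Every compressible countable Borel equivalence relation structurable by $n$-dimensional contractible complexes is structurable by such complexes of degree at most $B_n$. Here $B_n$ cannot be replaced by any number less than $2^{n/2}-1$.
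\end{corollary}

As in \cite{Ch}, the upper bound comes from a construction which applies to arbitrary complexes and preserves their homotopy type.

\begin{theorem}
\label{thm:upper}
Every locally countable $n$-dimensional simplicial complex is homotopy equivalent to an $n$-dimensional complex of degree at most $B_n$.

Moreover, let $S$ be a structuring of a countable Borel equivalence relation $(X,E)$ by $n$-dimensional complexes. Then there are a countable Borel equivalence relation $(Y,F)$, a Borel embedding $\iota : E \to F$ whose image meets every $F$-class, and a structuring $T$ of $F$ by $n$-dimensional complexes of degree at most $B_n$, such that $T|[\iota(x)]_F$ is homotopy equivalent to $S|[x]_E$ for all $x \in X$.
\end{theorem}

The lower bound holds even if the new complexes are allowed to have any dimension. Let $\mathbb{F}_2$ be the free group on two generators.

\begin{theorem}
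\label{thm:lower}
Let $E$ be the orbit equivalence relation of a free probability-measure-preserving Borel action of $(\mathbb{F}_2)^n$. Then $E$ is structurable by $n$-dimensional contractible complexes. If $E$ Borel embeds into a countable Borel equivalence relation structurable by contractible complexes of degree at most $d$, then $d + 1 \ge 2^{n/2}$.
\end{theorem}

The argument also has a purely combinatorial consequence.

\begin{theorem}
\label{thm:torus}
If a simplicial complex of degree at most $d$ admits a map to the torus $\R^n/\Z^n$ which is nonzero on $H_n(-;\R)$, then $d+1 \ge 2^{n/2}$. In particular, every simplicial complex homotopy equivalent to the $n$-torus has at least $2^{n/2}$ vertices.
\end{theorem}

The best previous lower bound on the number of vertices was $\exp(\Omega(\sqrt n))$, due to Frick--Hosseini--Myzelev--Narnapatti--Vasileuski \cite{FHMNV}. K\"uhnel--Lassmann \cite{KL} triangulated the $n$-torus with $2^{n+1}-1$ vertices, and Lutz conjectured that this is minimal; see \cite{LLN}, where the case $n=3$ is proved. Theorem~\ref{thm:torus} shows that the minimum is exponential in $n$, but does not prove Lutz's conjecture.

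The proof of Theorem~\ref{thm:upper} keeps the idea, due to Whitehead \cite{Wh} and adapted by Chen, of separating the simplices at a vertex by placing them in different parts of an auxiliary space. Chen uses a product of rays, which costs a factor of about $2^n$ in the degree. We use a complex built on a random subset of $\R^n$. Two typical points of a high-dimensional unit ball are at distance about $\sqrt2$, and we show that edges of about this length suffice. The proofs of Theorems~\ref{thm:lower} and~\ref{thm:torus} imitate the descent through stable minimal hypersurfaces of Schoen--Yau \cite{SY}. Each of $n$ steps gains a factor of almost $\sqrt2$ from a second variation inequality on a finite graph.

Section~\ref{sec:prelims} collects the known results that we use. The upper bound is proved in Sections~\ref{sec:lemmas}--\ref{sec:borel} and the lower bound, independently, in Sections~\ref{sec:descent}--\ref{sec:borel-lower}. Descriptive set theory appears only in Sections~\ref{sec:borel} and~\ref{sec:borel-lower}. Section~\ref{sec:remarks} says more about the sources of the methods, and Section~\ref{sec:problems} lists some open questions.

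\section{Preliminaries}
\label{sec:prelims}

We follow the conventions of \cite{Ch}. A \defn{simplicial complex} $S$ on a set $X$ is a family of nonempty finite subsets of $X$, containing the singletons and closed under passing to nonempty subsets. We write $|S|$ for its geometric realization, whose points are the probability vectors on $X$ supported on a simplex, and $|s| \subseteq |S|$ for the closed simplex spanned by $s \in S$. The number of elements of a finite set $A$ is $\#A$. We write $S|Y$ for the subcomplex induced on $Y \subseteq X$. ``$n$-dimensional'' means of dimension at most $n$, and \defn{locally countable} means that each vertex lies in countably many edges.

A complex on a poset is \defn{ordered} if its simplices are chains. The \defn{product} $S \times T$ of ordered complexes consists of the chains in the product poset whose two projections lie in $S$ and $T$. For locally finite complexes it triangulates $|S| \times |T|$.

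A \defn{structuring} of a countable Borel equivalence relation $(X,E)$ is a complex $S$ on $X$ which is Borel as a set of finite subsets of $X$, and each of whose simplices lies in one $E$-class. It is a structuring \emph{by} complexes of a given kind if every $S|[x]_E$ is of that kind. A \defn{Borel embedding} $(X,E) \to (Y,F)$ is a Borel injection $\iota$ with $x \mathrel{E} x' \iff \iota(x) \mathrel{F} \iota(x')$.

We use Chen's theorem as a first reduction. Only the existence of some bound depending on $n$ matters.

\begin{theorem}[Chen \cite{Ch}]
\label{thm:chen}
Theorem~\ref{thm:upper} holds with $M_n$ in place of $B_n$.
\end{theorem}

We also use the following standard facts.
\begin{itemize}
\item A Borel graph of degree at most $d$ has a proper Borel coloring with $d+1$ colors \cite[4.6]{KST}.

\item If a compressible $E$ Borel embeds into $F$, then $E$ is Borel isomorphic to the restriction of $F$ to an invariant Borel set \cite[2.3]{DJK}.

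\item (Gluing lemma \cite[7.5.7]{Br}.) Suppose that two CW complexes are unions $U \cup V$ and $U' \cup V'$ of subcomplexes. A map between them which restricts to homotopy equivalences $U \to U'$, $V \to V'$ and $U \cap V \to U' \cap V'$ is a homotopy equivalence.

\item (Acyclic carriers \cite[\S13]{Mu}.) Suppose that $s \mapsto N(s)$ assigns nonempty convex subsets of $\R^n$ to the simplices of a complex, monotonically. Any two augmentation-preserving chain maps to the singular chains of $\R^n$ which send each $s$ to a chain in $N(s)$ are joined by a chain homotopy with the same property.

\item Every nonempty open star-shaped subset of $\R^n$ is diffeomorphic to $\R^n$.

\item A Poisson random variable $N$ of mean $\mu$ satisfies $\Pr(N \le \mu/2) \le e^{-\mu/8}$, and $\Pr(N \ge k) \le 2^{-k}$ for $k \ge 6\mu$.
\end{itemize}
Open and closed Euclidean balls are denoted $B(x,r)$ and $\bar B(x,r)$.

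\section{Proofs}
\label{sec:proofs}

\subsection{Some lemmas}
\label{sec:lemmas}

By Theorem~\ref{thm:chen}, and since $C$ may be enlarged, it is enough to prove Theorem~\ref{thm:upper} for large $n$. We assume that $n$ is large until the end of Section~\ref{sec:borel}. Put
\[
d_n := 6e^4\, n^4\, e^{\sqrt{2n\ln n}}\, 2^{n/2}.
\]

\begin{lemma}
\label{lm:net}
There are a locally finite set $P \subseteq \R^n$ and a graph on $P$ such that:
\begin{enumerate}
\item[(a)] each $p \in P$ is equal or adjacent to at most $d_n$ points of $P$;
\item[(b)] each ball $B(x,1)$ contains at least $n^4/8$ points of $P$;
\item[(c)] if $p \in P \cap \bar B(x,1)$, then at most $n^2$ points of $P \cap B(x,1)$ are neither equal nor adjacent to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put
\[
\eta := 1/n, \qquad t := \sqrt{8 \ln n / n}, \qquad r := 1 + 2\eta, \qquad s := r\sqrt{2(1+t)} + \eta.
\]
Take a Poisson process on $\R^n/(10\Z)^n$ whose intensity gives a unit ball $n^4$ points on average, and let $P$ be its periodic lift. Join distinct points of $P$ at distance at most $s$. All sets considered below have diameter less than $10$, so the number of points of $P$ in each is a Poisson variable.

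Let $\Lambda := n^{-2}\Z^n$. Every point of $\R^n$ is within $\eta$ of $\Lambda$. So by the triangle inequality, (a)--(c) follow if, for all $x, p \in \Lambda$ with $|x-p| \le r$,
\begin{align}
\#\bigl(P \cap \bar B(x,s+\eta)\bigr) &\le d_n, \label{eq:a}\\
\#\bigl(P \cap B(x,1-\eta)\bigr) &\ge n^4/8, \label{eq:b}\\
\#\bigl(P \cap \bar B(x,r) \setminus B(p,s-\eta)\bigr) &\le n^2. \label{eq:c}
\end{align}
The mean in \eqref{eq:a} is
\[
n^4(s+\eta)^n \le n^4 (1+4\eta)^n\, 2^{n/2} e^{nt/2} \le d_n/6,
\]
and the mean in \eqref{eq:b} is at least $n^4/4$. For \eqref{eq:c}, translate so that $x = 0$. If $|y| \le r$ and $|y-p| \ge s-\eta$, then
\[
|y+tp|^2 = (1+t)|y|^2 + t(1+t)|p|^2 - t|y-p|^2 \le (1+t)^2r^2 - 2t(1+t)r^2 = (1-t^2)r^2.
\]
So the mean in \eqref{eq:c} is at most $n^4 r^n (1-t^2)^{n/2} \le e^2$.

Thus each of the conditions fails with probability at most $2^{-n^2}$. Up to periodicity there are only $e^{O(n \log n)}$ conditions, so with positive probability they all hold.
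\end{proof}

Fix such a $P$ and such a graph. For a nonempty compact $A \subseteq \R^n$ and $\eps > 0$, let $R_\eps(A)$ be the family of cliques $\tau \subseteq P$, including the empty one, for which
\[
A[\tau] := A \cap \bigcap_{p \in \tau} \bar B(\eps p, \eps) \ne \emptyset.
\]
Its nonempty members form a finite complex, and $A \subseteq A'$ implies $R_\eps(A) \subseteq R_\eps(A')$. Call $A$ \defn{round} if some diffeomorphism from an open neighborhood of $A$ onto $\R^n$ carries $A$ onto a closed ball.

\begin{lemma}
\label{lm:collapse}
Let $A$ be round, and let $\eps$ be sufficiently small depending on $A$. For each $0 \le k \le n$, there is a contractible $k$-dimensional complex contained in $R_\eps(A)$ which contains all nonempty members of $R_\eps(A)$ with at most $k$ elements.
\end{lemma}
\begin{proof}
Let $\Phi$ be a diffeomorphism witnessing that $A$ is round. For $a$ in a compact neighborhood of $A$, the function $y \mapsto |\Phi^{-1}(y) - a|^2$ has positive definite Hessian at $\Phi(a)$. By compactness it is convex on a ball around $\Phi(a)$ whose radius does not depend on $a$. So for small $\eps$, every closed $\eps$-ball meeting $A$ has convex image under $\Phi$. Hence $\Phi(A[\tau])$ is compact and convex for each $\tau \in R_\eps(A)$. It follows that $\psi := |\Phi|^2$ has exactly one local minimum point $c(\tau)$ on $A[\tau]$, and that this is the global minimum point.

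For a clique $\beta$ and a finite set $W$ of points adjacent to all points of $\beta$, define the \defn{block}
\[
[\beta, W] := \{\beta \cup \tau \mid \tau \subseteq W \text{ is a clique, possibly empty}\}.
\]
A \defn{pivot} of this block is a point of $W$ adjacent to all other points of $W$. Call an ordered partition of $R_\eps(A)$ into blocks \defn{admissible} if every subset of a member of a block lies in the same block or an earlier one.

\medskip\noindent
\emph{Step 1: an admissible partition.} For $\tau \in R_\eps(A)$, let
\[
\beta(\tau) := \{p \in \tau \mid |c(\tau) - \eps p| = \eps\}.
\]
The sets $A[\tau]$ and $A[\beta(\tau)]$ agree near $c(\tau)$, so $c(\beta(\tau)) = c(\tau)$. For each $\beta$ of the form $\beta(\tau)$, let $W_\beta$ be the set of $q \in P$ which are adjacent to all points of $\beta$ and satisfy $|c(\beta) - \eps q| < \eps$. Every $\tau \in [\beta, W_\beta]$ has $c(\beta) \in A[\tau] \subseteq A[\beta]$, so $c(\tau) = c(\beta)$. Therefore
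\[
\{\tau \in R_\eps(A) \mid \beta(\tau) = \beta\} = [\beta, W_\beta].
\]
Order these blocks by increasing $\psi(c(\beta))$, then by increasing $\#\beta$, breaking remaining ties arbitrarily. If $\tau' \subseteq \tau$, then $\psi(c(\tau')) \le \psi(c(\tau))$. In case of equality, $c(\tau') = c(\tau)$ and so $\beta(\tau') \subseteq \beta(\tau)$. Thus the partition is admissible.

Apply Lemma~\ref{lm:net}(b,c) with $x = c(\beta)/\eps$. Each point of $W_\beta$ has at most $n^2$ non-neighbors among the other points of $W_\beta$, and $\#W_\beta \ge n^4/8 - n^2\,\#\beta$. Since $n$ is large, each of our blocks $[\beta,W]$ with $\#\beta \le n$ satisfies
\begin{equation}
\label{eq:large}
\#W > (n - \#\beta)(2n^2+1).
\end{equation}

\medskip\noindent
\emph{Step 2: producing pivots.} Let $[\beta,W]$ be a block with $\#\beta \le n$ which satisfies \eqref{eq:large} and has no pivot. Choose $q \in W$, and let $w_1, \dotsc, w_l$ be the other points of $W$ not adjacent to $q$, so that $l \le n^2$. Replace $[\beta,W]$ by the sequence
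\[
[\beta,\, W \setminus \{w_1,\dotsc,w_l\}], \quad [\beta \cup \{w_1\}, W_1], \quad \dotsc, \quad [\beta \cup \{w_l\}, W_l],
\]
where $W_i$ is the set of neighbors of $w_i$ in $W \setminus \{w_{i+1}, \dotsc, w_l\}$. This sorts the members of $[\beta,W]$ by the last $w_i$ they contain, so the partition stays admissible. The first new block has pivot $q$. The others satisfy \eqref{eq:large} whenever $\#\beta + 1 \le n$, because $\#W_i \ge \#W - (2n^2+1)$.

After finitely many such replacements, every block $[\beta,W]$ with $\#\beta \le n$ has a pivot. Fix one pivot in each of these blocks.

\medskip\noindent
\emph{Step 3: the complex.} A block with pivot $q$ splits into pairs $\{\tau, \tau \cup \{q\}\}$ with $q \notin \tau$. Keep the pairs with $\#\tau \le k$, and order them by block and then by $\#\tau$. Since $k \le n$, these pairs cover all members of $R_\eps(A)$ with at most $k$ elements. They contain no set with more than $k+1$ elements.

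A proper subset $\tau' \ne \tau$ of $\tau \cup \{q\}$ has at most $k$ elements. It lies either in an earlier block, or in the same block, in which case $\tau' \setminus \{q\} \subsetneq \tau$. In both cases it belongs to an earlier pair. So the first pair consists of the empty set and a vertex, and adding each later pair is the reverse of an elementary collapse. The nonempty sets in these pairs form the required complex.
\end{proof}

We will apply this lemma to a nested family of round sets with small overlaps.

\begin{lemma}
\label{lm:sets}
Let $K$ be a finite $n$-dimensional complex. There are round sets $A_\sigma \subseteq \R^n$, for $\sigma \in K$, and $\delta > 0$ such that:
\begin{enumerate}
\item[(a)] $\sigma \subseteq \tau$ implies $A_\tau \subseteq A_\sigma$;
\item[(b)] for each $y \in \R^n$, the edges $e \in K$ such that $A_e$ is within distance $\delta$ of $y$ have at most $n(n+1)$ vertices altogether.
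\end{enumerate}
\end{lemma}
\begin{proof}
Choose points $\varphi(\tau) \in \R^n$, for $\tau \in K$, whose coordinates are all algebraically independent over $\Q$. Let $D_\sigma$ be the union of the convex hulls of $\{\varphi(\tau_0), \dotsc, \varphi(\tau_j)\}$ over all chains $\sigma \subseteq \tau_0 \subsetneq \dotsb \subsetneq \tau_j$ in $K$. Then $D_\sigma$ is compact and star-shaped about $\varphi(\sigma)$, and $\sigma \subseteq \tau$ implies $D_\tau \subseteq D_\sigma$.

Fix $y$. We first show that the edges $e$ with $y \in D_e$ have at most $n(n+1)$ vertices altogether. Say that a chain of simplices of positive dimension \defn{represents} $y$ if $y$ is a convex combination of the corresponding points $\varphi(\tau)$ with all coefficients positive. Such a chain has at most $n$ members. Choose a maximal sequence $c_1, \dotsc, c_j$ of chains representing $y$ in which each $c_i$ has $m_i \ge 1$ members not occurring in the earlier chains.

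Let $k_i$ be the field generated by the coordinates of $y$ and of the $\varphi(\tau)$ with $\tau \in c_1 \cup \dotsb \cup c_i$. One of the $m_i$ new points is a rational function of $y$, the other points of $c_i$, and at most $n-1$ coefficients of the convex combination. So $k_i$ has transcendence degree at most $n(m_i - 1) + (n-1) = nm_i - 1$ over $k_{i-1}$. Since $k_0$ has transcendence degree at most $n$ over $\Q$,
\[
n \sum_i m_i \le \operatorname{trdeg}_\Q k_j \le n + n\sum_i m_i - j,
\]
whence $j \le n$. If $y \in D_e$, then $y$ is represented by a chain of simplices containing $e$. By maximality these simplices occur in $c_1 \cup \dotsb \cup c_j$. Thus $e$ is contained in the largest member of some $c_i$, which gives the bound $n(n+1)$.

By compactness, there is $\delta > 0$ such that whenever some of the sets $D_e$ have empty intersection, so do their closed $2\delta$-neighborhoods. Now define $A_\sigma$, with $D_\sigma$ in its interior, by induction on $\dim \sigma$. Let $U_\sigma$ be the open $\delta_\sigma$-neighborhood of $D_\sigma$, where $0 < \delta_\sigma \le \delta$ is so small that $U_\sigma \subseteq A_{\sigma'}$ for all proper faces $\sigma'$ of $\sigma$. The set $U_\sigma$ is star-shaped, so there is a diffeomorphism $U_\sigma \to \R^n$. Let $A_\sigma$ be the preimage of a sufficiently large closed ball. Then (a) holds by construction, and (b) by the choice of $\delta$.
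\end{proof}

\subsection{The main construction}
\label{sec:construction}

Let $K$ be the $n$-skeleton of the full simplex on the set of \defn{colors} $\{0, \dotsc, M_n^2\}$. Take $A_\sigma$ and $\delta$ from Lemma~\ref{lm:sets}, and take $\eps \le \delta$ small enough for Lemma~\ref{lm:collapse} to apply to all of the $A_\sigma$. For $\sigma \in K$, let $C_\sigma \subseteq R_\eps(A_\sigma)$ be the contractible complex given by that lemma with $k = n - \dim\sigma$. Then
\begin{equation}
\label{eq:nested}
\sigma \subseteq \tau \implies C_\tau \subseteq C_\sigma.
\end{equation}
Indeed, if $\sigma \subsetneq \tau$, then each simplex of $C_\tau$ belongs to $R_\eps(A_\sigma)$ and has at most $n - \dim\tau + 1 \le n - \dim\sigma$ elements.

Now let $(X,S)$ be an $n$-dimensional complex. By Theorem~\ref{thm:chen}, we may assume that it has degree at most $M_n$. Choose a coloring $\chi : X \to \{0, \dotsc, M_n^2\}$ under which distinct vertices at graph distance at most $2$ get distinct colors. Declare $x < x'$ when $\chi(x) < \chi(x')$, and fix a linear order on $P$. Then $S$ and the $C_\sigma$ are ordered complexes. Define
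\[
T := \bigcup_{s \in S} (S|s) \times C_{\chi(s)}.
\]
This is a complex on $Y := \{(x,p) \mid p \text{ is a vertex of } C_{\{\chi(x)\}}\}$. It is $n$-dimensional, since $\dim C_{\chi(s)} \le n - \dim s$.

We claim that the projection $T \to S$ is a homotopy equivalence. Let $S_j$ be the $j$-skeleton of $S$, and let $T_j$ be the union of the terms of $T$ with $s \in S_j$. By \eqref{eq:nested}, $|T_j|$ is obtained from $|T_{j-1}|$ by attaching $|s| \times |C_{\chi(s)}|$ along $\partial|s| \times |C_{\chi(s)}|$, for each $j$-simplex $s$. In the same way, $|S_j|$ is obtained from $|S_{j-1}|$ by attaching each $|s|$ along $\partial|s|$. As $C_{\chi(s)}$ is contractible, the projections
\[
|s| \times |C_{\chi(s)}| \to |s|, \qquad \partial|s| \times |C_{\chi(s)}| \to \partial|s|
\]
are homotopy equivalences. By the gluing lemma and induction on $j$, so is each $T_j \to S_j$. The case $j = n$ is the claim.

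\subsection{The degree bound}

Fix $(x,p) \in Y$, and let $(x',p')$ be joined to it by an edge of $T$. Then $p'$ is equal or adjacent to $p$, which leaves at most $d_n$ choices for $p'$.

If $x' \ne x$, then $\{x,x'\} \in S$, and by \eqref{eq:nested}, $p$ is a vertex of $C_e$ for the edge $e = \{\chi(x),\chi(x')\}$ of $K$. So $A_e$ is within distance $\eps \le \delta$ of $\eps p$. By Lemma~\ref{lm:sets}(b), there are at most $n(n+1)$ possibilities for $\chi(x')$, counting $\chi(x)$ itself. The color $\chi(x')$ determines $x'$ among $x$ and its neighbors. Hence $T$ has degree at most
\[
n(n+1)\,d_n \le 12 e^4\, n^6\, e^{\sqrt{2n\ln n}}\, 2^{n/2}.
\]
This proves the first part of Theorem~\ref{thm:upper}.

\subsection{The Borel case}
\label{sec:borel}

Suppose that $S$ is a structuring of $(X,E)$. By Theorem~\ref{thm:chen}, we may again assume that its degree is at most $M_n$. The graph joining distinct vertices at distance at most $2$ is Borel and has degree at most $M_n^2$, so $\chi$ can be chosen to be Borel. All other choices in Section~\ref{sec:construction} concern finitely many finite complexes and do not depend on $S$. Thus $Y$ and $T$ are Borel.

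Put $(x,p) \mathrel{F} (x',p') \iff x \mathrel{E} x'$. Choose a vertex $p_i$ of $C_{\{i\}}$ for each color $i$, and put $\iota(x) := (x, p_{\chi(x)})$. Then $T$ is a structuring of $F$, and $\iota$ is a Borel embedding whose image meets every class. The projection $T|[\iota(x)]_F \to S|[x]_E$ is a homotopy equivalence by Section~\ref{sec:construction}.

This completes the proof of Theorem~\ref{thm:upper}, and so of the upper bound in Theorem~\ref{thm:main}. If $E$ is compressible, then it is isomorphic to an invariant restriction of $F$, and restricting $T$ gives the first assertion of Corollary~\ref{cor:compr}.

\subsection{The descent lemma}
\label{sec:descent}

From now on $n \ge 1$ is arbitrary. For $s > 0$, let
\[
\gamma_s(a) := (2\pi s)^{-1/2} e^{-a^2/2s},
\]
and let $G_s$ be the even function with $G_s'' = \gamma_s$ and $G_s(0) = 0$. Then $G_s'$ is an odd increasing bijection $\R \to (-\frac12,\frac12)$, and $|a|/2 - G_s(a)$ is nonnegative and bounded. For $0 < \lambda < 1$, define $L(\lambda) > 0$ by $G_1'(L(\lambda)) = \lambda/2$.

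Call a symmetric matrix $Q$ with nonnegative entries, indexed by a finite set $V$, \defn{contracting} if
\[
\sum_{v,w \in V} Q(v,w)\,\xi(v)\xi(w) \le \sum_{v \in V} \xi(v)^2 \qquad \text{for all } \xi : V \to \R.
\]

\begin{lemma}
\label{lm:descent}
Let $Q$ be contracting, let $h : V \to \R$, and let $0 < \lambda < 1$. There is $u : V \to [-L(\lambda), L(\lambda)]$ such that, with $f := h + u$, the matrix
\[
Q'(v,w) := \lambda\sqrt2\; Q(v,w) \exp\left( \frac{u(v)^2 + u(w)^2 - (f(v)+f(w))^2}{4} \right)
\]
is contracting.
\end{lemma}
\begin{proof}
The Perron--Frobenius theorem, applied to each irreducible component of $Q$, gives $\phi : V \to (0,\infty)$ with $Q\phi \le \phi$. Put $m(v) := \phi(v)^2$ and $c(v,w) := Q(v,w)\phi(v)\phi(w)$. Then $c$ is symmetric and $\sum_w c(v,w) \le m(v)$. For $u : V \to \R$, write $f := h+u$ and $\bar f(v,w) := (f(v)+f(w))/2$, and define
\[
J(u) := \sum_v m(v)\, G_1(u(v)) - \lambda \sum_{v,w} c(v,w)\, G_{1/2}(\bar f(v,w)).
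\]
The second sum is at most $\frac12 \sum_v m(v)|f(v)|$. Hence $J(u) \ge \frac{1-\lambda}{2} \sum_v m(v)|u(v)| - O(1)$, and $J$ attains its minimum. Let $u$ be a minimizer.

The first derivatives of $J$ vanish at $u$, that is,
\[
m(v)\,G_1'(u(v)) = \lambda \sum_w c(v,w)\, G_{1/2}'(\bar f(v,w)).
\]
So $|G_1'(u(v))| \le \lambda/2$, and therefore $|u(v)| \le L(\lambda)$.

The second derivative of $J$ at $u$ in any direction $\eta : V \to \R$ is nonnegative. Thus
\begin{align*}
\sum_v m(v)\,\gamma_1(u(v))\,\eta(v)^2
&\ge \lambda \sum_{v,w} c(v,w)\,\gamma_{1/2}(\bar f(v,w)) \left(\frac{\eta(v)+\eta(w)}{2}\right)^2 \\
&\ge \lambda \sum_{v,w} c(v,w)\,\gamma_{1/2}(\bar f(v,w))\, \eta(v)\eta(w).
\end{align*}
Substituting $\xi(v) = \phi(v)\sqrt{\gamma_1(u(v))}\,\eta(v)$ shows that the matrix
\[
\lambda\, Q(v,w)\, \frac{\gamma_{1/2}(\bar f(v,w))}{\sqrt{\gamma_1(u(v))\,\gamma_1(u(w))}}
\]
is contracting. This matrix is $Q'$.
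\end{proof}

\subsection{The lower bound}
\label{sec:lower}

In this section and the next, $\R^n$ carries the supremum norm, and chains have real coefficients.

Let $Z$ be a complex and let $b : |Z| \to \R^n$ be affine on simplices. Assume that $b$ is \defn{proper}, meaning that each bounded set meets the images of only finitely many simplices. Let $z$ be a possibly infinite simplicial $n$-cycle on $Z$. For $\rho > 0$, let $z_\rho$ be the finite chain obtained by restricting $z$ to the simplices whose images meet $[-\rho,\rho]^n$. The simplices occurring in $\partial z_\rho$ have images disjoint from this cube. So $b_* z_\rho$ defines an element of
\[
H_n(\R^n, \R^n \setminus \{0\}; \R) \cong \R,
\]
which does not depend on $\rho$. We call it the \defn{multiplicity} of $z$ over $\R^n$. It equals the signed sum of the coefficients of $z$ on the simplices lying over a generic point.

\begin{proposition}
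\label{prop:degree}
Let $Z,b,z$ be as above, with $z$ of nonzero multiplicity. Let $(Y,T)$ be a complex of degree at most $d$, let $g : Y \to \R^n$, and let $\theta$ be an augmentation-preserving chain map from the finite simplicial chains of $Z$ to those of $T$. Suppose that there is $R > 0$ such that for every $s \in Z$, the set
\[
b(|s|) \cup \{g(y) \mid y \text{ is a vertex of a simplex occurring in } \theta(s)\}
\]
has diameter at most $R$. Then $d+1 \ge 2^{n/2}$.
\end{proposition}
\begin{proof}
Fix $0 < \lambda < 1$ and $\eps > 0$. Put $L := L(\lambda)$ and $\ell := LR/\eps$, and take $\rho > R + \ell$. Let $(V,T_0)$ be the finite subcomplex of $T$ generated by the simplices occurring in $\theta(s)$, where $s$ ranges over all faces of simplices occurring in $z_\rho$. On each simplex of $T_0$, the values of $g$ have diameter at most $R$.

\medskip\noindent
\emph{Step 1: every $g' : V \to \R^n$ within distance $\ell$ of $g$, extended affinely, vanishes somewhere on $|T_0|$.}
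Let $N(s)$ be the closed $(R+\ell)$-neighborhood of $b(|s|)$, which is convex. On the subcomplex of $Z$ generated by $z_\rho$, the chain maps $b_*$ and $g'_*\theta$ both send each $s$ to a chain in $N(s)$. So they are joined by a chain homotopy with the same property. For $s$ occurring in $\partial z_\rho$, we have $0 \notin N(s)$. Hence $g'_*\theta z_\rho$ and $b_* z_\rho$ define the same nonzero element of $H_n(\R^n, \R^n \setminus \{0\};\R)$. This would be impossible if $g'$ avoided $0$.

\medskip\noindent
\emph{Step 2: descent.}
For $v,w \in V$, put $Q_0(v,w) := 1/(d+1)$ if $\{v,w\} \in T_0$ (including when $v = w$), and $Q_0(v,w) := 0$ otherwise. This matrix is symmetric with row sums at most $1$, so it is contracting. Let $h = (h_1, \dotsc, h_n) := (\eps/R)\, g$. Apply Lemma~\ref{lm:descent} successively with $h_1, \dotsc, h_n$. We obtain functions $u_i : V \to [-L,L]$ and $f_i = h_i + u_i$ such that
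\[
Q_n(v,w) := (\lambda\sqrt2)^n\, Q_0(v,w) \exp\left( \sum_{i=1}^n \frac{u_i(v)^2 + u_i(w)^2 - (f_i(v)+f_i(w))^2}{4} \right)
\]
is contracting.

\medskip\noindent
\emph{Step 3: evaluation at a common zero.}
The map $(R/\eps)(f_1, \dotsc, f_n)$ is within distance $\ell$ of $g$. By Step~1, there is a probability vector $a$, supported on a simplex of $T_0$, such that $\sum_v a(v) f_i(v) = 0$ for all $i$. Let $v,w$ be independent random vertices with distribution $a$. Then $Q_0(v,w) = 1/(d+1)$ surely, and
\[
\Ex\, (f_i(v)+f_i(w))^2 = 2\,\Ex f_i(v)^2.
\]
Since $Q_n$ is contracting, $\Ex\, Q_n(v,w) \le \sum_{y \in V} a(y)^2 \le 1$. By Jensen's inequality,
\begin{equation}
\label{eq:jensen}
0 \ge \Ex \ln Q_n(v,w) = n \ln(\lambda\sqrt2) - \ln(d+1) + \frac12 \sum_{i=1}^n \left( \Ex\, u_i(v)^2 - \Ex f_i(v)^2 \right).
\end{equation}
Fix $v_0$ in the support of $a$. Then $|h_i(v) - h_i(v_0)| \le \eps$ surely. As $f_i(v)$ has mean zero,
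\[
\Ex f_i(v)^2 \le \Ex\, (f_i(v) - h_i(v_0))^2 \le \Ex\, (|u_i(v)| + \eps)^2 \le \Ex\, u_i(v)^2 + 2L\eps + \eps^2.
\]
So \eqref{eq:jensen} gives
\[
\ln(d+1) \ge n\ln(\lambda\sqrt2) - n(L\eps + \eps^2/2).
\]
The constant $L$ depends only on $\lambda$. Let $\eps \to 0$, and then let $\lambda \to 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Passing to a subcomplex, we may assume that the complex is finite and carries an $n$-cycle $z_0$ with nonzero image in $H_n(\R^n/\Z^n;\R)$. Let $Z$ be the covering complex pulled back from $\R^n \to \R^n/\Z^n$. It also has degree at most $d$.

The given map lifts to a $\Z^n$-equivariant map $|Z| \to \R^n$. By a straight-line homotopy, this is equivariantly homotopic to an equivariant map $b$ which is affine on simplices. Since there are finitely many orbits of simplices, $b$ is proper and the images of simplices have bounded diameter. Let $z$ be the full lift of $z_0$. Counting over a generic point shows that the multiplicity of $z$ is the coefficient of the fundamental class in the image of $z_0$, which is nonzero. Apply Proposition~\ref{prop:degree} with $T = Z$, with $g$ the restriction of $b$ to the vertices, and with $\theta$ the identity.
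\end{proof}

\subsection{The Borel lower bound}
\label{sec:borel-lower}

We now prove Theorem~\ref{thm:lower}. A Borel embedding may distort distances without bound, so we must find a cycle that avoids the badly distorted simplices. For this we use $\ell^2$-methods, as in \cite{Ga}.

Let $\Gamma := (\mathbb{F}_2)^n$ act freely on $X$, preserving the probability measure $\mu$, with orbit equivalence relation $E$. Order the Cayley tree of $\mathbb{F}_2$ by directing its edges along the generators, and let $Z$ be the product of $n$ copies of this ordered complex. Then $Z$ is a locally finite, contractible, $n$-dimensional complex on $\Gamma$. The left action of $\Gamma$ preserves the order and is free on simplices, with finitely many orbits. For $x \in X$, define
\[
j_x : \Gamma \to [x]_E, \qquad j_x(\gamma) := \gamma^{-1}x.
\]
The complex $j_x(Z)$ depends only on $[x]_E$. These complexes form a structuring $S$ of $E$, which proves the first assertion of the theorem.

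Let $\iota : (X,E) \to (Y,F)$ be a Borel embedding, and let $T$ be a structuring of $F$ by contractible complexes of degree at most $d$. We may assume that every $F$-class meets $\iota(X)$. By the Lusin--Novikov theorem there is a Borel map $\pi : Y \to X$ with $\iota(\pi(y)) \mathrel{F} y$ for all $y$.

There is also a Borel chain map $\theta$ from $S$ to $T$ which extends $\iota$ and sends each simplex to a finite integer chain in the corresponding $F$-class. To construct it, proceed by induction on dimension. Given $\theta(\partial s)$, contractibility provides a finite integer chain in that class with this boundary. There are only countably many candidates, so Lusin--Novikov lets us choose one as $\theta(s)$ in a Borel way.

For an $n$-simplex $s \in S$, let $D(s) < \infty$ be the diameter, in the graph metric of $S$, of
\[
s \cup \{\pi(y) \mid y \text{ is a vertex of a simplex occurring in $\theta(s')$, for some face } s' \subseteq s\}.
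\]

\begin{lemma}
\label{lm:cycle}
There are $R > 0$, $x \in X$, and a nonzero, possibly infinite, real $n$-cycle $z$ on $Z$ such that $D(j_x(s)) \le R$ for every $s$ occurring in $z$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the Hilbert space of square-summable $n$-chains of $Z$. Consider the von Neumann algebra of essentially bounded measurable families $A = (A_x)_{x \in X}$ of operators on $\mathcal H$ satisfying $A_{\gamma x} = \gamma A_x \gamma^{-1}$. It is a matrix algebra over $L^\infty(X,\mu) \rtimes \Gamma$, and has the faithful finite trace
\[
\tr A := \sum_s \int_X \langle A_x s, s \rangle \, d\mu(x),
\]
where $s$ ranges over representatives of the orbits of $n$-simplices.

Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the subspace of cycles, regarded as a constant family. The Cayley tree of $\mathbb{F}_2$ has a nonzero square-summable $1$-cycle: send a unit of flow across one edge, and split it equally at every vertex on both sides. The product of $n$ such cycles is a nonzero cycle in $\mathcal H$. Hence $\tr \Pi > 0$.

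Let $\Pi^R_x$ be the projection onto the closed span of the simplices $s$ with $D(j_x(s)) > R$. This family belongs to our algebra, and $\tr \Pi^R \to 0$ as $R \to \infty$. Fix $R$ with $\tr \Pi^R < \tr \Pi$. Suppose that $\Pi^R_x$ were injective on cycles for all $x$. The polar decomposition of $\Pi^R \Pi$ would then give a partial isometry $U$ in the algebra with $U^*U = \Pi$ and $UU^* \le \Pi^R$, whence $\tr\Pi \le \tr\Pi^R$. So some $\Pi^R_x$ annihilates a nonzero cycle $z$.
\end{proof}

Take $R,x,z$ from the lemma. Let $s_0$ be a simplex occurring in $z$, and let $o = (o_1, \dotsc, o_n)$ be an interior point of $|s_0|$. Each $o_i$ is interior to an edge of the $i$th tree, and so separates that tree into two sides. Let $b_i$ be the distance from $o_i$ in that tree, taken with opposite signs on the two sides, and let
\[
b := (b_1, \dotsc, b_n) : |Z| \to \R^n.
\]
This map is proper and affine on simplices, and adjacent vertices of $Z$ have images at distance at most $1$. Moreover $b^{-1}(0) = \{o\}$, and $b$ is a homeomorphism near $o$. So the multiplicity of $z$ is, up to sign, its coefficient on $s_0$, which is nonzero.

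Apply Proposition~\ref{prop:degree} to the subcomplex of $Z$ generated by the simplices occurring in $z$, the complex $T|[\iota(x)]_F$, the map $g := b \circ j_x^{-1} \circ \pi$, and the chain map $\theta \circ j_x$. The diameter hypothesis holds because $D(j_x(s)) \le R$ for all $s$ occurring in $z$. We conclude that $d+1 \ge 2^{n/2}$. This proves Theorem~\ref{thm:lower}, and with it the lower bound in Theorem~\ref{thm:main}.

Finally, consider the relation on $X \times \N$ in which $(x,i)$ and $(x',i')$ are equivalent when $x \mathrel{E} x'$. It is compressible, and $E$ embeds into it. It is structurable by $n$-dimensional contractible complexes, obtained by attaching a ray to each vertex of $S$. So Theorem~\ref{thm:lower} gives the second assertion of Corollary~\ref{cor:compr}.

\subsection{Some remarks}
\label{sec:remarks}

As in \cite{Ch}, one can attach trees to $T$ so that every vertex lies in exactly $\lfloor B_n \rfloor$ edges.

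Several ingredients of the upper bound have well-known antecedents. Random coverings with small multiplicity, as in Lemma~\ref{lm:net}, go back to Erd\H{o}s--Rogers \cite{ER}. In Lemma~\ref{lm:collapse}, Step~1 is a version of Wegner's sweep of a family of convex sets \cite{We}. Steps~2 and~3 use the matching tree technique of Bousquet-M\'elou--Linusson--Nevo \cite{BLN}. They are a collapsible form of the fact that a clique complex is highly connected when small sets of vertices have common neighbors; see Meshulam \cite{Me} and Kahle \cite{Ka}. The count in Lemma~\ref{lm:sets} is a variant of the classical bound on the multiplicity of a map in general position.

In Lemma~\ref{lm:descent}, the functional $J$ plays the role of the weighted area of the hypersurface $\{f = 0\}$. The passage from $Q$ to $Q'$ corresponds to the use of the stability inequality in \cite{SY}. The function $h$ confines the hypersurface, as in Gromov's $\mu$-bubbles \cite{Gr}. Metric versions of the Schoen--Yau descent were developed by Guth \cite{Gu} and Papasoglu \cite{Pa}; these compare a minimal hypersurface with spheres, whereas we use a second derivative. The Gaussians are chosen so that nothing is lost in the Euclidean model. For the kernel $Q(a,a') = \gamma_2(a-a')$ on $\R$, with $\lambda = 1$ and $f(a) = u(a) = a$, the formula for $Q'$ gives $\sqrt{\gamma_1(a)\gamma_1(a')}$, which is the kernel of a projection.

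\section{Problems}
\label{sec:problems}

The factor $e^{\sqrt{2n\ln n}}$ in $B_n$ comes from making the edges in Lemma~\ref{lm:net} slightly longer than $\sqrt2$, so that condition (c) holds. We do not know whether such a factor is necessary.

\begin{problem}
Is $\Delta_n \le n^{O(1)}\, 2^{n/2}$? What is $\Delta_2$? (The bound $\Delta_2 \le 10$ is stated in \cite{Ch}.)
\end{problem}

By Theorems~\ref{thm:upper} and~\ref{thm:torus}, the least degree of a complex homotopy equivalent to the $n$-torus is $2^{n/2+o(n)}$. Our construction does not preserve the homeomorphism type.

\begin{problem}
Does the $n$-torus have a triangulation of degree $2^{n/2+o(n)}$?
\end{problem}

The proof of Theorem~\ref{thm:lower} uses the product structure of $(\mathbb{F}_2)^n$ to find the map $b$.

\begin{problem}
Does the degree bound of Theorem~\ref{thm:lower} hold for every probability-measure-preserving countable Borel equivalence relation whose $n$th $\ell^2$-Betti number is nonzero?
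\end{problem}

\end{document}
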